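\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\Qbar{\overline{\mathbb Q}}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\bb{\mathfrak{b}}
\def\mm{\mathfrak{m}}
\def\D{\Delta}
\def\ep{\epsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\divisor}{div}

\title{The index of boundaries on normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of de Fernex and Hacon, the multiplier ideal of a pair on a
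normal variety is computed by a boundary. We prove a quantitative form of this
theorem: a boundary of index dividing $m$ computes the multiplier ideal up to
the $1/m$-th power of the Jacobian ideal. We then show that the error term
cannot be traded for a computable bound on the index. In fact, in dimension at
least nine no algorithm computes the multiplier ideal of a normal variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal quasi-projective variety over an algebraically closed field
of characteristic zero, and let $Z$ be an effective formal linear combination
of proper closed subschemes. Recall that a {\it boundary} on $X$ is an
effective $\Q$-divisor $\D$ such that $m(K_X+\D)$ is Cartier for some
$m \ge 1$. We call the least such $m$ the {\it index} of $\D$. De Fernex and
Hacon \cite{dFH} attached to $(X,Z)$ a multiplier ideal $\J(X,Z)$ whose
definition involves no boundary. Their main theorem states that nevertheless
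$$
\J(X,Z) = \J((X,\D);Z)
$$
for a suitable boundary $\D$. This is what makes vanishing theorems available
on varieties that are not $\Q$-Gorenstein.

The index of $\D$ is the place where a chain of ideals $\J_m(X,Z)$ stabilizes.
It is produced by the Noetherian property, and as Graf points out in
\cite[Section~4]{Gra}, it is hard to tell how large it is. When $K_X$ is
numerically $\Q$-Cartier the question can be avoided, since $\J(X,Z)$ can be
read off from any log resolution \cite{BdFFU}. No such formula holds in
general, as jumping numbers can be irrational \cite{Urb} and can accumulate
\cite{WD}. The theory of complements \cite{Bir,OAI} bounds the index of
boundaries on log terminal varieties, but it does not apply beyond them. The
analogue of the theorem for test ideals was recently proved in \cite{Aji}.

The purpose of this paper is to determine to what extent the index can be
controlled. Let $W \subset X$ be the subscheme defined by the Jacobian ideal of
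$X$, and set
$$
\ep(X,Z) := \sup\{ t \ge 0 \mid \J(X,Z+tW) = \J(X,Z) \}.
$$
This number is positive. If $(X,Z)$ is log terminal, it is the log canonical
threshold of $W$. Our first result is the following refinement of the theorem
of de Fernex and Hacon.

\begin{thm}\label{thm:effective}
For every pair $(X,Z)$ as above and every $m \ge 2$, there is a boundary $\D$
on $X$ such that $m(K_X+\D)$ is Cartier and
$$
\J\big(X,Z+\tfrac 1m W\big) \subseteq \J((X,\D);Z) \subseteq \J(X,Z).
$$
In particular, $\J(X,Z) = \J((X,\D);Z)$ as soon as $m > 1/\ep(X,Z)$.
\end{thm}

No divisibility condition is imposed on $m$, and no constant depending on the
dimension appears. The theorem follows from an inequality between the limiting
relative canonical divisors $K_{m,Y/X}$ of \cite{dFH}, their limit
$K^-_{Y/X}$, and the Mather relative canonical divisor $\widehat K_{Y/X}$.

\begin{thm}\label{thm:inequality}
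For every resolution $Y \to X$ and every $m \ge 1$, we have
$$
m K_{m,Y/X} \ \ge\ \big\lceil (m+1) K^-_{Y/X} \big\rceil - \widehat K_{Y/X}.
$$
\end{thm}

Equality is attained on singular varieties for every $m$ and in every dimension
at least two.

The bound in Theorem~\ref{thm:effective} still involves an invariant defined
through multiplier ideals. What one would really like is a bound in terms of
the equations of $X$, such as their number, degree and height. This would give
an algorithm for $\J(X,Z)$, as there is in the $\Q$-Gorenstein case.
Theorem~\ref{thm:effective} does give an algorithm away from jumping numbers
(Corollary~\ref{cor:algorithm}). The larger part of the paper is devoted to
showing that in general there is no such bound.

\begin{thm}\label{thm:noncomputable}
Let $n \ge 9$. There is no algorithm which, given equations for a normal affine
variety $X$ of dimension $n$ over $\Qbar$, returns any one of the following:
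\begin{enumerate}
\item[(a)] generators of the multiplier ideal $\J(X)$;
\item[(b)] an integer $m_0$ such that $\J(X) = \J(X,\D)$ for some boundary $\D$
of index at most $m_0$;
\item[(c)] a positive rational lower bound for $\ep(X,0)$.
\end{enumerate}
\end{thm}

The proof goes as follows. To a counter machine we associate a free group
$\Gamma$ acting on a lattice of rank nine, together with a rational hyperplane
which touches the limit set of $\Gamma$ exactly when the machine runs forever.
We then construct a singularity whose exceptional divisor is the quotient by
$\Gamma$ of an infinite union of toric varieties. The log discrepancies of a
boundary give a $\Gamma$-invariant convex function, and such functions detect
the convex hull of the limit set.

Several ideas are borrowed from elsewhere. The use of the diagonal and of the
Jacobian ideal in the study of multiplier ideals goes back to
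\cite{LS,DEL,Tak,Eis}. It was applied to Weil divisors in \cite{BdFF}, and
those methods should also give estimates of order $1/m$, with an error
depending on auxiliary choices. Our encoding of machines is a variant of the
infinite Post correspondence problem, whose connection with reversible machines
is due to Ruohonen \cite{Ruo}; a similar encoding was used for self-affine sets
by Dube \cite{Dub}. The action of $\Gamma$ is convex cocompact in the sense of
\cite{DGK}. The singularities are versions with boundary of Tsuchihashi's cusps
\cite{Tsu}, built by a formal quotient in the manner of Mumford \cite{Mum}.

Theorems~\ref{thm:inequality} and~\ref{thm:effective} are proved in
Sections~\ref{sect:K} and~\ref{sect:index}. From Section~\ref{sect:machines}
on, the ground field is $\Qbar$.

\section{Limiting relative canonical divisors}\label{sect:K}

Let $X$ be a normal variety of dimension $n$, and let $f \colon Y \to X$ be a
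resolution. We choose canonical divisors with $f_*K_Y = K_X$. For a divisor $D$
on $X$, the divisor $f^\natural D$ is defined by
$\O_Y(-f^\natural D) = (\O_X(-D)\cdot\O_Y)^{\vee\vee}$.

\begin{defi}[\cite{dFH}]
For $m \ge 1$, we set
$$
K_{m,Y/X} := K_Y - \tfrac 1m f^\natural(mK_X)
\quad\text{and}\quad
K^-_{Y/X} := \lim_{k \to \infty} K_{k!,Y/X}.
$$
\end{defi}

These divisors are exceptional, and $K_{m,Y/X} \le K_{mq,Y/X} \le K^-_{Y/X}$
for all $m,q \ge 1$ \cite[Remark~3.3]{dFH}. The {\it Mather relative canonical
divisor} $\widehat K_{Y/X}$ is the largest divisor such that the image of
$f^*\Omega^n_X \to \O_Y(K_Y)$ lies in $\O_Y(K_Y - \widehat K_{Y/X})$. The
coefficient of a prime divisor $E$ in any of these depends only on $\val_E$.

We start with a bound on base loci in the spirit of the Lipman--Sathaye theorem.

\begin{lem}\label{lem:koszul}
Let $L$ be an invertible sheaf on a smooth variety $Y$ of dimension $n$, with
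$H^i(Y,L) = 0$ for $i > 0$. For any regular functions $x_1,\dots,x_n$ on $Y$,
the base ideal of $L$ contains the ideal of the zero scheme of
$dx_1 \wedge \dots \wedge dx_n$.
\end{lem}

\begin{proof}
Let $U \subseteq Y$ be an affine open set. Denote by $p$ and $q$ the two
projections of $Y \times U$, and identify $U$ with the diagonal in
$Y \times U$. Let $C$ be the Koszul complex of the functions
$p^*x_i - q^*x_i$, placed in degrees $-n,\dots,0$. It has an augmentation
$\alpha \colon C \to \O_U$. Applying
$R\mathcal{H}om(-,\O_{Y\times U})[n]$ to $\alpha$ and using the self-duality of
$C$, we get a morphism $\beta \colon \omega_U^{-1} \to C$ in the derived
category.

The composition $\alpha\beta \colon \omega_U^{-1} \to \O_U$ is a map of
sheaves, so it can be computed locally. Let $y_1,\dots,y_n$ be local
coordinates, and write $p^*x_i - q^*x_i = \sum c_{ij}(p^*y_j - q^*y_j)$. The
exterior powers of $(c_{ij})$ lift $\alpha$ to the Koszul resolution of $\O_U$,
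and the dual map is multiplication by $\det(c_{ij})$ in degree zero. On the
diagonal we have $c_{ij} = \partial x_i/\partial y_j$. Hence $\alpha\beta$ is,
up to sign, multiplication by $dx_1 \wedge \dots \wedge dx_n$.

Tensoring with $p^*L$, we obtain a factorization of this multiplication map as
$$
H^0(U, L \otimes \omega_U^{-1}) \to \mathbb{H}^0(Y \times U, C \otimes p^*L)
\to H^0(U,L).
$$
The terms of $C \otimes p^*L$ are sums of copies of $p^*L$, which has no higher
cohomology. Therefore the middle group is a quotient of
$H^0(Y,L) \otimes \O(U)$, and the second map is induced by evaluation. The
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
The round-up is continuous from the left, so it suffices to prove that
\begin{equation}\label{eq:ineq-k}
m K_{m,Y/X} \ge \big\lceil (m+1) K_{k,Y/X} \big\rceil - \widehat K_{Y/X}
\end{equation}
for every $k \ge 1$. We may assume that $X$ is affine and that $f$ is a
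projective log resolution of $\O_X(-mK_X)$ and $\O_X(-kK_X)$. The $\Q$-divisor
$P := K_{k,Y/X} - K_Y$ is then $f$-nef, and its fractional part has simple
normal crossing support. Let
$$
L := K_Y + \lceil (m+1)P \rceil = \big\lceil (m+1)K_{k,Y/X} \big\rceil - mK_Y.
$$
By the relative Kawamata--Viehweg theorem, $\O_Y(L)$ has no higher cohomology.
Since $f_*L = -mK_X$, its global sections are sections of $\O_X(-mK_X)$.
Applying Lemma~\ref{lem:koszul} to all $n$-tuples of regular functions on $X$,
we see that
$$
\O_Y(L - \widehat K_{Y/X}) \subseteq \O_X(-mK_X)\cdot\O_Y
= \O_Y(mK_{m,Y/X} - mK_Y)
$$
at all points of codimension one. This is \eqref{eq:ineq-k}.
\end{proof}

\begin{eg}
Let $d = 2m+1$, let $X = \A^2/\mu_d$ be the cone over a rational normal curve
of degree $d$, and let $E \subset Y$ be the exceptional curve of the blow-up of
the vertex. Then $K^-_{Y/X} = (\frac 2d - 1)E$ and $\widehat K_{Y/X} = E$. The
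sheaf $\O_X(-mK_X)$ is generated by the sections $h\,(du \wedge dv)^{-m}$ with
$h$ homogeneous of degree $2m$, so $mK_{m,Y/X} = -mE$. Since
$\lceil 2(m+1)/d \rceil = 2$, equality holds in Theorem~\ref{thm:inequality}.
Products with affine spaces give examples in higher dimensions.
\end{eg}

The next comparison is known (cf.\ \cite{dFD}); we include the short argument.

\begin{lem}\label{lem:jacobian}
If $f^{-1}(W)$ is a divisor, then
$\widehat K_{Y/X} - K_{1,Y/X} \le f^{-1}(W)$.
\end{lem}

\begin{proof}
We may assume that $X \subset \A^{n+c}$. Let $q_1,\dots,q_c$ vanish on $X$.
Wedge product with $dq_1 \wedge \dots \wedge dq_c$, followed by division by the
volume form of $\A^{n+c}$, defines a homomorphism $\Omega^n_X \to \O_X$, that
is, a section of $\O_X(-K_X)$. The values of these homomorphisms generate the
Jacobian ideal. On $Y$, such a value lies in
$\O_Y(K_Y - \widehat K_{Y/X} - f^\natural K_X)
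= \O_Y(K_{1,Y/X} - \widehat K_{Y/X})$.
\end{proof}

\section{Boundaries of given index}\label{sect:index}

Let $(X,Z)$ be as in the introduction. We recall what we need from
\cite[Sections~3--5]{dFH}. For a log resolution $f \colon Y \to X$ of $Z$ and
$\O_X(-mK_X)$, the ideal sheaf
$$
\J_m(X,Z) := f_*\O_Y\big(\lceil K_{m,Y/X} - f^{-1}(Z) \rceil\big)
$$
does not depend on $f$. We have
$\J_m(X,Z) \subseteq \J_{mq}(X,Z) \subseteq \J(X,Z)$, with equalities when $m$
is sufficiently divisible. If $\D$ is a boundary such that $m(K_X+\D)$ is
Cartier, then
\begin{equation}\label{eq:dFH}
\J((X,\D);Z) \subseteq \J_m(X,Z).
\end{equation}
For every $m \ge 2$ there is such a boundary for which equality holds in
\eqref{eq:dFH}, namely the $m$-compatible boundary constructed in
\cite[Theorem~5.4]{dFH}.

Note that $\J_m(X,Z+tW) = \J_m(X,Z)$ for fixed $m$ and small $t > 0$. Hence
$\ep(X,Z) > 0$.

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
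Choose $k$ such that $\J(X,Z+\frac 1mW) = \J_k(X,Z+\frac 1mW)$, and let $f$ be
a log resolution of $Z$, $W$, $\O_X(-kK_X)$ and $\O_X(-mK_X)$. By
\eqref{eq:ineq-k} and Lemma~\ref{lem:jacobian}, we have
$$
K_{m,Y/X} \ge K_{k,Y/X} - \tfrac 1m\big(\widehat K_{Y/X} - K_{k,Y/X}\big)
\ge K_{k,Y/X} - \tfrac 1m f^{-1}(W).
$$
Therefore
\begin{equation}\label{eq:sandwich}
\J\big(X,Z+\tfrac 1m W\big) \subseteq \J_m(X,Z) \subseteq \J(X,Z),
\end{equation}
and we conclude by taking $\D$ with equality in \eqref{eq:dFH}.
\end{proof}

In this way $\J(X,Z)$ can also be bounded from above by ideals that are
computed on a single resolution.

\begin{cor}\label{cor:algorithm}
Let $Z$ be a proper closed subscheme such that
$\mathcal{I}_Z^c \subseteq \mathcal{I}_W$ for some $c \ge 1$. For $t \ge c/m$,
we have
$$
\J_m(X,tZ) \subseteq \J(X,tZ) \subseteq \J_m\big(X,(t - \tfrac cm)Z\big).
$$
If $t > 0$ is not a jumping number of $(X,Z)$, then the two outer ideals agree
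for all large $m$. In particular, over $\Qbar$ there is an algorithm that
computes $\J(X,tZ)$ for every such rational $t$.
\end{cor}

\begin{proof}
We have $\J(X,tZ) \subseteq \J(X,(t-\frac cm)Z + \frac 1mW)$, so the inclusions
follow from \eqref{eq:sandwich}. If $t$ is not a jumping number, then
$\J_m(X,tZ) = \J(X,tZ) = \J(X,(t-\frac cm)Z)$ for large $m$. The ideals $\J_m$
can be computed by algorithmic resolution of singularities \cite{BM}, and one
increases $m$ until the outer ideals agree.
\end{proof}

\section{Counter machines and limit sets}\label{sect:machines}

A {\it counter machine} is a finite program acting on finitely many
non-negative integer counters, all initially zero. Each instruction either
increments a counter, or halts, or branches according to whether a counter is
zero and decrements it if it is not. The set of counter machines that never
halt is not recursively enumerable \cite{Min}.

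\begin{defi}
A {\it labelled graph} is a finite connected graph $\G$ with a base vertex $o$,
in which every oriented edge $e$ carries two non-empty reduced words $g_1(e)$
and $g_2(e)$ in the letters $a^{\pm 1},b^{\pm 1}$. We require that reversing
$e$ inverts both words, and that for $i = 1,2$ the words $g_i(e)$ of the
oriented edges leaving any given vertex begin with distinct letters. An
{\it end} is an infinite reduced path $\xi$ starting at $o$. It is
{\it matched} if $g_1(\xi) = g_2(\xi)$.
\end{defi}

Here labels are extended to paths by concatenation. Each $g_i$ sends reduced
paths to reduced words, and is injective on reduced paths starting at $o$.

\begin{prop}\label{prop:graph}
From a counter machine one can compute a labelled graph with at least two ends,
which has no matched end if the machine halts, and two matched ends otherwise.
\end{prop}

\begin{proof}
A {\it gate} of type $(k,\alpha,\beta)$ is an oriented cycle with vertex set
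$\Z/k$, whose edges $j \to j+1$ are all labelled $(a^\alpha,a^\beta)$; here
$k,\alpha,\beta \ge 1$. A {\it network} consists of finitely many gates joined
by oriented edges labelled $(b,b)$, called {\it wires}, such that at most one
wire starts and at most one wire ends at each vertex. A positive integer $N$
travels in a network by the following rule. Suppose that it arrives along a
wire at the vertex $j$ of a gate. If $N = \alpha r$ for an integer $r$, and a
wire starts at $j+r$, then $\beta r$ leaves along this wire. Otherwise the
process stops.

We first simulate the machine by a network. We assign a prime $p$ to each
counter, and store the counter as the exponent of $p$ in $N$. Gates of types
$(1,1,p)$ and $(1,p,1)$ increment and decrement it. A gate of type $(p,1,1)$
with one wire entering at $0$ sorts integers by their residue modulo $p$. The
same gate with wires entering at the vertices $-r$ and one wire leaving at $0$
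merges wires that carry distinct residues $r$. By combining these, we can
branch according to whether a counter is zero. We can also merge two wires,
provided that some counter is always zero on the first and always positive on
the second; we call this a merge {\it along} that counter.

Two arbitrary wires are merged by recording the history of the computation, as
in \cite{Mor}. We use two extra counters $y,y'$, with $y' = 0$ at the start. On
each of the two wires we insert a loop that transfers $y$ to $y'$ one unit at a
time; the entrance to this loop is a merge along $y'$. Both wires then enter a
common loop which, as long as $y' > 0$, decrements $y'$ and increments $y$
twice. The first wire enters just before the test of $y'$, and the second
between the two increments. Both entrances are merges along $y$, and at the
exit $y' = 0$ again.

Letting the halting instructions lead to gates with no outgoing wire, we obtain
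a network with one input wire, in which the input $N = 1$ travels forever if
and only if the machine does not halt.

Take two copies of this network. Replace their input wires by edges that start
at a new vertex $o$ and are labelled $(b,\,bab)$ and $(ab,\,abab)$,
respectively. Let $\G$ be the connected component of $o$. It is a labelled
graph with at least two ends.

Suppose that a matched end has an initial segment $w$ which finishes with a
wire and satisfies $g_2(w) = g_1(w)\,a^Nb$, with $N \ge 1$. This holds with
$N=1$ for its first edge. The $g_1$-label of the rest of the path begins with
$a^Nb$. So the path must run through $r = N/\alpha$ edges of the next gate and
then leave along a wire. The resulting segment $w'$ satisfies
$g_2(w') = g_1(w')\,a^{\beta r}b$. Thus a matched end follows the computation
in one of the two copies. Conversely, an infinite computation gives a matched
end in each copy.
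\end{proof}

From now on we fix a machine and its graph $\G$, and let
$\Gamma := \pi_1(\G,o)$.

Choose $a,b \in \mathrm{SL}_2(\Z)$ and four disjoint closed arcs
$I_s \subset \PP^1(\R)$ with rational endpoints, indexed by
$s \in \{a^{\pm1},b^{\pm1}\}$, such that
$$
sx \in I_s \quad\text{and}\quad |sx| \ge 2|x|
\qquad\text{for all non-zero vectors } x \notin I_{s^{-1}}.
$$
High powers of two hyperbolic matrices with no common eigenvector will do. For
a reduced word $w = s_1\cdots s_r$, let $I_w := s_1\cdots s_{r-1}I_{s_r}$. By
induction,
\begin{equation}\label{eq:pingpong}
wx \in I_w \quad\text{and}\quad |wx| \ge 2^r|x|
\qquad\text{for } x \notin I_{s_r^{-1}}.
\end{equation}
The derivative of $w$ on $\PP^1(\R)$ is $|x|^2/|wx|^2$, so $I_w$ has length at
most $4^{1-r}\pi$. The arcs attached to the initial segments of an infinite
reduced word are nested, and therefore shrink to a point. This defines a
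continuous equivariant injection from infinite reduced words to $\PP^1(\R)$.

The group $\Gamma$ acts through $(g_1,g_2)$ on the lattice
$$
V_\Z := S^2\Z^2 \otimes S^2\Z^2
$$
and on the nine-dimensional space $V := V_\Z \otimes \R$. It preserves the
symmetric bilinear form given by
$\langle x^2 \otimes y^2, x'^2 \otimes y'^2\rangle = \det(x,x')^2\det(y,y')^2$.
We fix a Euclidean norm on $V$ with $|x^2 \otimes y^2| = |x|^2|y|^2$.

\begin{defi}
For an end $\xi$, let $\lambda_\xi := x^2 \otimes y^2$, where $x$ and $y$ are
unit vectors on the lines attached to $g_1(\xi)$ and $g_2(\xi)$. The
{\it limit set} is the compact set $\Lambda := \{\lambda_\xi\}$. We denote by
$\Phi$ the convex cone generated by $\Lambda$, and we set
$$
\Omega := \{ v \in V \mid \langle v,\lambda\rangle > 0
\text{ for all } \lambda \in \Lambda\}.
$$
\end{defi}

Both cones are $\Gamma$-invariant, and $\Omega$ is open. We have
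$\langle\lambda_\xi,\lambda_\xi\rangle = 0$, and
$\langle\lambda_\xi,\lambda_{\xi'}\rangle > 0$ for $\xi \ne \xi'$.

Let $\ell$ be the integral linear form on $V$ with
$\ell(x^2\otimes y^2) = \det(x,y)^2$. By Proposition~\ref{prop:graph}, if the
machine halts then $\ell > 0$ on $\Lambda$, and otherwise $\ell$ vanishes at
two distinct points of $\Lambda$.

\begin{lem}\label{lem:dynamics}
We view the elements of $\Gamma$ as reduced paths starting at $o$.
\begin{enumerate}
\item[(a)] If $\gamma_j \to \xi_+$ and $\gamma_j^{-1} \to \xi_-$, then there
are numbers $c_j \to \infty$ such that $\gamma_j/c_j$ converges to the
endomorphism $v \mapsto \langle \lambda_{\xi_-},v\rangle\,\lambda_{\xi_+}$.
\item[(b)] For every end $\xi$, there is a sequence $\gamma_j$ as in
{\rm (a)} such that $\gamma_j\lambda_\xi \to 0$ and $\gamma_j\xi$ converges to
an end different from $\xi_+$.
\end{enumerate}
\end{lem}

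\begin{proof}
Let $w_j = g_i(\gamma_j)$, and let $x_\pm$ be unit vectors on the lines
attached to $g_i(\xi_\pm)$. By \eqref{eq:pingpong}, the operator norms
$\|w_j\|$ tend to infinity, and every accumulation point of $w_j/\|w_j\|$ has
rank one and image $\R x_+$. The same argument applied to the adjugate
$w_j^{-1}$ shows that its kernel is $\R x_-$. It is therefore the map
$z \mapsto \pm\det(x_-,z)\,x_+$, and (a) follows.

For (b), take initial segments $p_j$ of $\xi$ of increasing length which all
finish at the same vertex, and a fixed path $p$ from $o$ to this vertex. Let
$\gamma_j := p\,p_j^{-1}$. If $x$ is a unit vector on the line attached to
$g_i(\xi)$, then $g_i(p_j)^{-1}x \to 0$ by \eqref{eq:pingpong}. Hence
$\gamma_j\lambda_\xi \to 0$. The path $p_j^{-1}$ and the part of $\xi$ that
follows $p_j$ begin with different edges. So, along a subsequence, $\gamma_j$
and $\gamma_j\xi$ converge to different ends.
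\end{proof}

Every sequence of distinct elements of $\Gamma$ has a subsequence as in (a).
Consequently, as $\gamma \to \infty$, and uniformly for $v$ in compact subsets
of $\Omega$,
\begin{equation}\label{eq:escape}
|\gamma v| \to \infty \quad\text{and}\quad
\mathrm{dist}\big(\gamma v/|\gamma v|,\Lambda\big) \to 0.
\end{equation}
In particular, $u(\gamma v) \to +\infty$ for every linear form $u$ that is
positive on $\Lambda$. Since $\Lambda \cap \Omega = \emptyset$, the action of
$\Gamma$ on $\Omega/\R_{>0}$ is properly discontinuous. It is also free,
because $\Gamma$ has no torsion.

\begin{lem}\label{lem:cocompact}
Let $Q \subset \Omega$ be a finite set, possibly empty, and let $\K$ be the
convex cone generated by $\Lambda$ and $\Gamma Q$. Then $\K$ is closed and
contains no line, and $\K \smallsetminus \Omega = \R_{\ge 0}\Lambda$. Moreover,
$\K \cap \Omega = \R_{>0}\Gamma\K_{\min}$, where
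$$
\K_{\min} := \{ v \in \K \mid 1 = |v| \le |\gamma v|
\text{ for all } \gamma \in \Gamma\}
$$
is a compact subset of $\Omega$.
\end{lem}

\begin{proof}
The cone $\K$ is generated by the set
$S := \Lambda \cup \{ v/|v| : v \in \Gamma Q\}$, which is compact by
\eqref{eq:escape}. The form $\langle \lambda + \lambda', \cdot\,\rangle$ is
positive on $S$ for any distinct $\lambda,\lambda' \in \Lambda$, so $\K$ is
closed and contains no line. A non-negative combination of elements of $S$ lies
in $\Omega$ unless it is a multiple of a single point of $\Lambda$. By
\eqref{eq:escape}, every orbit in $\Omega$ has an element of least norm.
Finally, $\K_{\min}$ is closed, and it misses $\Lambda$ by
Lemma~\ref{lem:dynamics}(b).
\end{proof}

\section{Periodic fans and their models}\label{sect:models}

In this section we realize the action of $\Gamma$ on an algebraic singularity.
A ray of a fan $\Sigma$ in $V$ is said to be {\it interior} if it meets the
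interior of the support $|\Sigma|$. The {\it star} of a ray is the union of the
cones that contain it.

\begin{defi}\label{defi:fan}
A {\it periodic fan} is a $\Gamma$-invariant fan $\Sigma$ in $V$, with finitely
many orbits of cones, such that:
\begin{enumerate}
\item[(i)] every cone is generated by part of a basis of $V_\Z$ and is
contained in $\Omega \cup \{0\}$;
\item[(ii)] the star of every ray meets its non-trivial translates only at the
origin;
\item[(iii)] every cone that meets the interior of $|\Sigma|$ has an interior
ray.
\end{enumerate}
\end{defi}

Such a fan is locally finite on $\Omega$. By (ii), the rays of a cone lie in
distinct orbits, and these orbits determine the cone up to $\Gamma$. Let $I$ be
the set of orbits of rays, let $I_0 \subseteq I$ consist of the interior ones,
and choose a primitive generator $v_i$ in each orbit. On the toric variety
$\mathbb{T}(\Sigma)$, which is smooth and locally of finite type, let
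$\widetilde D_i$ be the union of the toric divisors in the orbit $i$. For
$i \in I_0$, the divisor $E_i$ attached to $v_i$ is a complete toric variety.

\begin{defi}\label{defi:model}
A {\it model} of $\Sigma$ consists of a projective birational morphism
$f \colon Y \to X$ from a smooth variety to a normal affine variety, a point
$x \in X$, and a reduced simple normal crossing divisor
$D = \sum_{i \in I} D_i$ on $Y$, with each $D_i$ smooth but possibly empty or
disconnected, such that:
\begin{enumerate}
\item[(i)] the reduced fiber $F$ over $x$ is $\bigcup_{i \in I_0} D_i$;
\item[(ii)] for $i \in I_0$, there is an isomorphism $D_i \cong E_i$ which
identifies the normal bundles, and identifies $D_j|_{D_i}$ with
$\widetilde D_j|_{E_i}$ for all $j \ne i$;
\item[(iii)] there is an effective divisor $H = \sum h_iD_i$ such that $-H$ is
$f$-ample.
\end{enumerate}
\end{defi}

\begin{rmk}\label{rmk:models}
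By (iii), the exceptional locus of $f$ is contained in $D$. By (ii) and
adjunction, $K_Y + D$ has degree zero on all curves in $F$. A cone with an
interior ray determines an irreducible stratum of $D$ contained in $F$. If the
cone has dimension eight, we call it a {\it wall}; its stratum is then a curve.

For a $\Gamma$-invariant function $\psi$ which is linear on the cones of
$\Sigma$, let $D_\psi := \sum \psi(v_i)D_i$. By toric geometry on the $E_i$,
the divisor $D_\psi$ has non-negative degree on the curve of a wall if and only
if $\psi$ is convex across that wall. If this holds for all walls, then
$D_\psi$ is nef on $F$.
\end{rmk}

\begin{rmk}\label{rmk:refine}
Let us subdivide a cone of dimension at least two, and all its translates, at
the sum of the generators. The result $\Sigma'$ is again a periodic fan. Let
$\mu \colon Y' \to Y$ be the blow-up of the intersection of the corresponding
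divisors $D_j$, and let $D'$ be the reduced preimage of $D$. Then $(Y',D')$ is
a model of $\Sigma'$. Indeed, the old components of $F$ are blown up along
toric strata, and a new component, if there is one, is the projectivization of
the sum of the $\O_Y(D_j)$ over a toric stratum. Moreover,
$K_{Y'}+D' = \mu^*(K_Y+D)$ and $\mu^*D_\psi = D'_\psi$.

We call a sequence of such operations a {\it refinement}. By \cite{DP},
finitely many subdivisions of this kind make any rational piecewise linear
function on a regular cone linear on all the new cones. Applying this to one
cone in each orbit, we get the same statement for $\Gamma$-invariant functions.
\end{rmk}

\begin{prop}\label{prop:existence}
There is a periodic fan $\Sigma$ which has a model, such that
$\Phi \cap \Omega \subset |\Sigma|$ and every cone meeting $\Phi \cap \Omega$
has only interior rays.
\end{prop}

\begin{proof}
We divide the proof into four steps.

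{\it Step 1: a locally polyhedral cone.}
By Lemma~\ref{lem:cocompact}, we can choose a finite set
$Q \subset V_\Z \cap \Omega$ generating a cone whose interior contains
$\Phi_{\min}$. Let $\K$ and $S$ be as in that lemma and its proof. The interior
of $\K$ contains $\Phi \cap \Omega$.

Let $v \in \partial\K \cap \Omega$, and let $U_v$ be the cone of linear forms
that are non-negative on $\K$ and vanish at $v$. We claim that every non-zero
$u \in U_v$ is positive on $\Lambda$. If $u(\lambda_\xi) = 0$, then the cone
generated by $v$ and $\lambda_\xi$ lies in $\partial\K$. Apply to it the
sequence of Lemma~\ref{lem:dynamics}(b). In the limit we find two distinct
points of $\Lambda$ whose sum lies in $\partial\K$. This is absurd, since the
sum belongs to $\Phi \cap \Omega$.

By the claim and \eqref{eq:escape}, there are $\delta > 0$ and a finite set
$S_0 \subset S \smallsetminus \Lambda$ spanning $V$ such that
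$u \ge \delta|u|$ on $S \smallsetminus S_0$ for all $u \in U_v$. In particular,
$v$ lies in the rational polyhedral cone $\K_0$ generated by $S_0$. Suppose
that a form $u'$ is non-negative on $\K_0$ and vanishes at $v$, and join it by
a segment to a non-zero element of $U_v$. The inequality above shows that the
segment cannot leave $U_v$ at a non-zero point, and the segment cannot pass
through zero because $S_0$ spans $V$. Thus $u' \in U_v$. So $\K_0 \subseteq \K$
have the same tangent cone at $v$, and therefore they agree near $v$.

{\it Step 2: the fan.}
By Step~1 and cocompactness, there is a finite non-empty set $U$ of integral
linear forms, non-negative on $\K$ and positive on $\Lambda$, such that $\K$ is
defined by forms in $\Gamma U$ near every point of $\K \cap \Omega$. On
$\K \cap \Omega$, let
$$
h(v) := \min_{u \in \Gamma U} u(v).
$$
This minimum is locally finite by \eqref{eq:escape}, and it vanishes exactly on
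the boundary. For $u \in \Gamma U$, consider the closed cone
$\{v \in \K \mid u(v) \le u'(v) \text{ for all } u' \in \Gamma U\}$. It misses
$\Lambda$ by Lemma~\ref{lem:dynamics}(b). Hence it has a compact base in
$\Omega$, and is rational polyhedral. These cones and their faces form an
invariant fan, with finitely many orbits, on which $h$ is strictly concave. The
group $\Gamma$ acts freely on its non-zero cones.

We now apply equivariantly, first repeated barycentric subdivisions, and then
star subdivisions making all cones regular \cite{KKMS}. Let $\Sigma$ be the
resulting fan. We can make its cones small enough that condition (ii) of
Definition~\ref{defi:fan} holds, and that no cone meeting $\Phi \cap \Omega$
has a ray in $\partial\K$. Condition (iii) holds because $h$ is linear on cones
and is positive exactly in the interior. Adding to $h$, at each subdivision, a
small non-negative function supported on the stars of the new rays, and
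clearing denominators, we obtain an invariant integral function $h' \ge 0$
which is linear on the cones of $\Sigma$ and strictly concave across its walls.

{\it Step 3: a formal model.}
Consider the formal completion of $\mathbb{T}(\Sigma)$ along
$\bigcup_{i \in I_0}\widetilde D_i$. Each of its toric affine charts is
disjoint from all its translates. We can therefore form the quotient by
$\Gamma$, which is a Noetherian formal scheme $\mathfrak{Y}$ with a simple
normal crossing divisor $\sum \mathfrak{D}_i$. Its reduced scheme $F$ is the
union of closed subschemes isomorphic to the $E_i$, so it is proper. It is
connected, because the interior of $\K$ is connected. The sheaf
$\O(-\mathfrak{D}_{h'})$ is ample on $F$.

For $u \in U$ and $r \ge 1$, the series of characters
$$
\theta_{u,r} := \sum_{\gamma \in \Gamma} \chi^{\,r\,u\circ\gamma}
$$
converges by \eqref{eq:escape}, and defines a section of
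$\O(-r\mathfrak{D}_h)$. Take a point of $F$, lifted to the torus orbit of a
cone $\sigma$, and choose $u \in U$ with a translate $u_0$ equal to $h$ on
$\sigma$. The value of $\theta_{u,r}/\chi^{ru_0}$ at this point is
$\sum z_\gamma^r$, where $\gamma$ runs over the elements such that
$u\circ\gamma = u_0$ on $\sigma$, and the $z_\gamma$ are non-zero constants.
The number of these elements is at least one, and at most a constant $R$
independent of the point. By Newton's identities, one of the first $R$ power
sums is non-zero. It follows that the functions $\theta_{u,r}^{R!/r}$, for
$u \in U$ and $r \le R$, generate $\O(-R!\,\mathfrak{D}_h)$, which is an ideal
of definition.

These functions define a proper adic morphism
$\mathfrak{Y} \to \mathrm{Spf}\,\widehat A$, where
$\widehat A = \Qbar[[z_1,\dots,z_s]]$. By Grothendieck's existence theorem
\cite[5.1.8, 5.4.5]{EGA}, $\mathfrak{Y}$ and the $\mathfrak{D}_i$ are the
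completions of closed subschemes $\widehat Y \supset \widehat D_i$ of a
projective space over $\widehat A$. These subschemes are regular.

{\it Step 4: approximation.}
Let $A$ be the henselization of $\Qbar[z_1,\dots,z_s]$ at the origin, with
maximal ideal $\mm$. Choose finite sets of homogeneous generators for the
ideals of $\widehat Y$ and of the $\widehat D_i$. We require the set for
$\widehat D_i$ to contain the one for $\widehat Y$, and also $z_1,\dots,z_s$
when $i \in I_0$. Each of these subschemes is covered by finitely many open
sets $\{q \ne 0\}$ on which it is cut out by $c$ of its generators
$p_1,\dots,p_c$, where $c$ is its codimension. After replacing $q$ by a power,
this is expressed by identities $qp = \sum r_jp_j$, one for each generator $p$.

We regard these identities as polynomial equations in the coefficients of all
the polynomials involved, keeping the generators $z_1,\dots,z_s$ fixed. By
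Artin's theorem \cite[Theorem~1.10]{Art}, they have a solution over $A$ that is
congruent to the given one modulo $\mm^2$. We get projective $A$-schemes
$Y \supset D_i$ that agree with $\widehat Y \supset \widehat D_i$ over
$A/\mm^2$.

At every closed point, the new schemes are cut out by the same number of
equations as the old ones, with the same linear parts. Hence $Y$ is regular of
dimension nine and $D = \sum D_i$ has simple normal crossings. For $i \in I_0$,
the divisor $D_i$, its intersections with the other $D_j$, and its first
infinitesimal neighborhood are all defined over $A/\mm^2$, so they have not
changed. In particular $-D_{h'}$ is ample on $F$, hence ample over $A$.

We spread out over an affine \'etale neighborhood of the origin in $\A^s$,
small enough that $Y$ is a smooth variety and these properties persist. Let
$f \colon Y \to X$ be the Stein factorization. Every curve contracted by $f$
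lies in the support of the effective divisor $H := D_{h'}$, so $f$ is
birational. This is a model of $\Sigma$.
\end{proof}

\section{Non-computability of multiplier ideals}

We keep the notation of the last two sections.

\begin{defi}\label{defi:test}
A {\it test} for the machine consists of the following:
\begin{enumerate}
\item[(i)] a periodic fan $\Sigma$, a model $f \colon Y \to X$ of $\Sigma$ with
its divisor $H$, and a cone $\tau \in \Sigma$ on which $\ell$ vanishes;
\item[(ii)] a function $\phi \in \O(X)$ with $\divisor_Y(\phi) = 2H + G$, where
$G$ is smooth and $D+G$ is reduced with simple normal crossings;
\item[(iii)] an ideal $\bb \subseteq \O_X$ with $\bb\cdot\O_Y = \O_Y(-H-T)$,
where $T$ is the sum of the $D_i$ such that the orbit $i$ contains no ray of
$\tau$.
\end{enumerate}
Let $\pi \colon \widetilde X \to X$ be the normalization of $X$ in the
quadratic extension generated by $\sqrt\phi$. The test {\it passes} if
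$\bb\cdot\O_{\widetilde X} \subseteq \J(\widetilde X)$ in a neighborhood of
$\pi^{-1}(x)$, and it {\it fails} otherwise.
\end{defi}

Note that $G \ne 0$, since it is ample on $F$. So $\widetilde X$ is a normal
affine variety of dimension nine. By Bertini's theorem, any data as in (i) can
be completed to a test after replacing $H$ by a multiple.

As usual, a pair whose boundary need not be effective is called {\it sub-klt}
if all its log discrepancies are positive.

\begin{lem}\label{lem:cover}
A test passes if and only if, after shrinking $X$ around $x$, there is a
$\Q$-divisor $\Theta$ on $Y$ such that $K_Y + \Theta \sim_\Q 0$,
$f_*\Theta \ge \frac 12 f_*G$, and $(Y,\Theta - H - T)$ is sub-klt.
\end{lem}

\begin{proof}
The ideal $\J(\widetilde X)$ is the largest of the ideals
$\J(\widetilde X,\D)$. So the test passes if and only if, after shrinking $X$,
there is a boundary $\D$ on $\widetilde X$ whose log discrepancies satisfy
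$a_E(\widetilde X,\D) + \val_E(\bb) > 0$ for all divisors $E$ over
$\widetilde X$. This condition is preserved by averaging $\D$ with its
conjugate, so we may take $\D = \pi^*\D_X$ with $\D_X \ge 0$. Then
$$
K_{\widetilde X} + \D = \pi^*\big(K_X + \tfrac 12 f_*G + \D_X\big).
$$
This divisor is $\Q$-Cartier near $\pi^{-1}(x)$ if and only if
$K_X + \frac 12 f_*G + \D_X \sim_\Q 0$ near $x$. In that case, let
$K_Y + \Theta$ be the pullback of the latter divisor. By
\cite[Proposition~5.20]{KM}, applied to the normalized double cover of $Y$, the
condition on log discrepancies says precisely that $(Y,\Theta-H-T)$ is sub-klt.
\end{proof}

\begin{prop}\label{prop:halts}
If the machine halts, then every test passes.
\end{prop}

\begin{proof}
In this case $\ell > 0$ on $\Lambda$. Take an integral linear form that is
positive on $\tau \smallsetminus \{0\}$, and subtract from it a large multiple
of $\ell$. We get a form $u$ that is positive on $\tau \smallsetminus \{0\}$
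and negative on $\Lambda$. On $\Omega$, define
$$
\psi(v) := \max\big\{0,\ \max_{\gamma \in \Gamma} u(\gamma v)\big\}.
$$
By \eqref{eq:escape} the maximum is locally finite. Thus $\psi$ is invariant,
convex, and rational piecewise linear.

Write $T = D_t$. The function $t$ is non-negative, and it vanishes only on the
translates of $\tau$. Therefore $\psi$ and $t$ have no common zero on
$|\Sigma| \smallsetminus \{0\}$.

Let $\mu \colon Y' \to Y$ be a refinement such that $\psi$ is linear on its
cones, and let $H'$ be as in Definition~\ref{defi:model}(iii) for $Y'$. Fix
rational numbers $0 < \delta \ll \ep \ll 1$. By Remark~\ref{rmk:models}, the
divisor $\ep D'_\psi - \delta H' - (K_{Y'}+D')$ is ample on the fiber over $x$,
so it is ample after we shrink $X$. Let $C$ be an effective $\Q$-divisor that
is $\Q$-linearly equivalent to it, with coefficients less than one and with
general smooth support. Set
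$$
\Theta' := D' - \ep D'_\psi + \delta H' + C + \mu^*\big(H + \tfrac 12 G\big).
$$
Then $K_{Y'} + \Theta' \sim_\Q 0$ and $\Theta' \ge \frac 12\mu^*G$. The divisor
$$
\Theta' - \mu^*(H+T)
= D' - \ep D'_\psi - D'_t + \delta H' + C + \tfrac 12 \mu^*G
$$
has simple normal crossing support, and all its coefficients are less than one.
Hence $\Theta := \mu_*\Theta'$ satisfies the conditions of
Lemma~\ref{lem:cover}.
\end{proof}

\begin{prop}\label{prop:runs}
If the machine does not halt, then some test fails.
\end{prop}

\begin{proof}
Let $\lambda \ne \lambda'$ be points of $\Lambda$ at which $\ell$ vanishes, so
that $\lambda + \lambda' \in \Phi \cap \Omega$. Take the fan and the model of
Proposition~\ref{prop:existence}. After a refinement, $\ell$ vanishes on the
smallest cone $\tau$ containing $\lambda+\lambda'$. Complete these data to a
test. Suppose that it passes, and let $\Theta$ be as in Lemma~\ref{lem:cover}.

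The exceptional divisors of $f$ are components of $D$, so we can write
$$
B := \Theta - H - \tfrac 12 G = D - P + C,
$$
where $P$ is supported on $D$, and $C$ is effective with no component in $D$.
Since $K_Y + B \sim_\Q 0$, the divisors $P$ and $C$ have the same degree on
every curve in $F$.

Let $\Sigma^*$ be the union of the cones all of whose rays are interior. It is
a neighborhood of $\Phi \cap \Omega$. A non-zero point $v \in \Sigma^*$
determines a monomial valuation $\val_v$ at the generic point of a stratum of
$D$, which depends only on the orbit of $v$. Its log discrepancy with respect
to $(Y,B)$ is
$$
\psi(v) := \val_v(P) - \val_v(C).
$$
On each cone, $\val_v(P)$ is linear and $\val_v(C)$ is the minimum of finitely
many rational linear forms. Thus $\psi$ is an invariant, continuous, rational
piecewise linear function on $\Sigma^*$.

We claim that $\psi$ is convex on $\Phi \cap \Omega$. To check this, we may
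pass to a refinement, replacing $B$ by its log pullback, and assume that $\psi$
is linear on each cone meeting $\Phi \cap \Omega$. On such a cone, $\val_v(C)$
is then linear and vanishes on the generators, so it is zero. Hence $C$ does
not contain the curve $R$ of any wall meeting $\Phi \cap \Omega$, and
$P\cdot R = C\cdot R \ge 0$. By Remark~\ref{rmk:models}, $\psi$ is convex
across all these walls. So it is convex near every point of the convex set
$\Phi \cap \Omega$, which proves the claim.

Since $\psi$ is bounded on the compact set $\Phi_{\min}$, there is a constant
$c$ such that $|\psi(v)| \le c\min_\gamma|\gamma v|$ on $\Phi \cap \Omega$. By
Lemma~\ref{lem:dynamics}(b), the right hand side tends to zero as $v$ tends to
$\lambda$ or to $\lambda'$. Letting $s \to 0^+$ in
$$
(1+s)\,\psi(\lambda+\lambda') \le \psi(\lambda + s\lambda')
+ \psi(s\lambda + \lambda'),
$$
we obtain $\psi(\lambda+\lambda') \le 0$. As $\psi$ is rational piecewise
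linear, there is a non-zero integral point $v \in \tau$ with $\psi(v) \le 0$.
The valuation $\val_v$ is divisorial, and $\val_v(G) = \val_v(T) = 0$.
Therefore $\psi(v)$ is also its log discrepancy with respect to
$(Y,\Theta-H-T)$. This contradicts the fact that this pair is sub-klt.
\end{proof}

We have not made the construction of Section~\ref{sect:models} effective. It
will be enough to search for its outcome.

\begin{lem}\label{lem:enumerate}
There is an algorithm which, given a counter machine, enumerates its tests.
\end{lem}

\begin{proof}
We describe a periodic fan by a finite set of cones containing a representative
of each orbit. We first show that such descriptions can be enumerated.

By compactness, an integral vector $v$ lies in $\Omega$ if and only if there is
an integer $r \ge 1$ such that
$$
\langle v, x^2 \otimes y^2 \rangle \ge |x|^2|y|^2/r
\qquad\text{for all } x \in I_{g_1(p)},\ y \in I_{g_2(p)}
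$$
and all reduced paths $p$ of length $r$ starting at $o$. For each $r$, this
condition is decidable by Tarski's theorem. Suppose that it holds for all the
generators of the given cones. Fix a unit vector $x_0$ outside the four arcs
$I_s$. If $v$ is one of the generators and $\gamma \in \Gamma$ has length
$l \ge r$, then \eqref{eq:pingpong} gives
$$
\langle \gamma v, x_0^2 \otimes x_0^2\rangle
= \langle v, \gamma^{-1}(x_0^2 \otimes x_0^2)\rangle \ge 16^l/r.
$$
We can therefore compute $l_0$ such that $|\gamma v| > |v|$ for all non-zero
$v$ in the given cones and all $\gamma$ of length at least $l_0$. Applying this
to both $\gamma$ and $\gamma^{-1}$, we see that
$\gamma\sigma \cap \sigma' = \{0\}$ for any such $\gamma$ and any two of the
given cones $\sigma,\sigma'$. The remaining conditions in
Definition~\ref{defi:fan} are thus reduced to a finite computation, which also
yields the varieties $E_i$ with their divisors and normal bundles.

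The rest of a test, including the isomorphisms in
Definition~\ref{defi:model}(ii) and an embedding that exhibits the ampleness of
$-H$, is given by finitely many polynomials over $\Qbar$. The required
conditions on them can be checked by Gr\"obner basis computations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noncomputable}]
Suppose that there is an algorithm as in (a). The formation of the ideals
$\J_m$, and hence of $\J$, commutes with taking the product with an affine
space. So the algorithm can be used in dimension nine, and it allows us to
decide whether a given test passes. Given a counter machine, enumerate its
tests as in Lemma~\ref{lem:enumerate}, and stop when one of them fails. By
Propositions~\ref{prop:halts} and~\ref{prop:runs}, this procedure stops if and
only if the machine does not halt. The set of such machines would then be
recursively enumerable, a contradiction.

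Given $m_0$ as in (b), we have $\J(X) = \J_{m_0!}(X)$ by \eqref{eq:dFH}, and
the latter ideal is computable. So an algorithm for (b) gives one for (a).
Finally, an algorithm for (c) gives one for (b) by
Theorem~\ref{thm:effective}.
\end{proof}

\begin{rmk}
Multiplier ideals on normal surfaces are computable, by
\cite[Theorem~1.3]{BdFFU}. We do not know what happens in dimensions three to
eight. Our argument also does not decide whether the single condition
$\J(X) = \O_X$ can be checked by an algorithm. That question is related to the
conjectural constructibility of log terminal singularities in families
(see \cite{Kim}).
\end{rmk}

\end{document}
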